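\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}
\usepackage[T1]{fontenc}

\title[Laminar structure of nef classes]{Laminar structure of nef classes on
compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it AMS Classification}: 32U40, 32Q15, 32W20, 37F75}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\begin{abstract}
We prove that on a compact K\"ahler manifold, the $p$-th power of a nef class of
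numerical dimension $p$ is represented by an integral of pieces of submanifolds of
codimension $p$ along which the class is flat. If the class contains a positive current
$T$ with bounded potentials, this applies to $T^p$, which is moreover laminar when the
potentials are H\"older continuous. It follows that a positive closed current with
bounded potentials either has a K\"ahler class or vanishes on a holomorphic disc.
\end{abstract}

\maketitle

\section*{Introduction}

A positive closed current directed by a lamination by curves in a complex surface is an
integral of leaves. For smooth laminations this goes back to Sullivan \cite{sul}.
Dujardin \cite{approx} removed the transverse regularity assumption for currents dominated
by a uniformly laminar one, and Forn\ae ss, Wang and Wold \cite{fww} removed it in general.

A harder problem is to find the leaves when no lamination is given in advance. If
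$T=dd^cu$ is positive and $T^{p+1}=0$, one would like $T^p$ to be made of submanifolds of
codimension $p$ on which $u$ is pluriharmonic. For rough potentials this is false locally.
Indeed, Dujardin \cite{wermer} constructed a current in the bidisc with $T\wedge T=0$,
whose potential is $C^{1,\gamma}$ for all $\gamma<1$, and whose support contains no
holomorphic disc.\\

We prove that on a compact K\"ahler manifold the leaves exist, in every dimension and
codimension (Theorems \ref{thm_woven} and \ref{thm_laminar}). The terminology is recalled
in \S\ref{subs_def}.

\begin{theo}
Let $T$ be a positive closed $(1,1)$ current with bounded potentials on a compact K\"ahler
manifold of dimension $n$. Assume that $T^{p+1}=0$, where $1\leq p\leq n-1$. Then $T^p$ is
woven, and $T$ vanishes on its plaques. If the potentials of $T$ are H\"older continuous,
then $T^p$ is laminar.
\end{theo}

The existence of plaques requires no assumption on potentials at all.

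\begin{theo}
Let $\alpha$ be a nef class of numerical dimension $p$ on a compact K\"ahler manifold of
dimension $n$, with $1\leq p\leq n-1$. Then $\alpha^p$ contains a woven positive closed
current, such that the potential of any positive closed current in $\alpha$ is
pluriharmonic or identically $-\infty$ on almost every plaque.
\end{theo}

When $\alpha$ is the pull-back of a K\"ahler class by a fibration, the fibres provide such
a current. Theorem 2 says that a measured substitute for this fibration, with fibres of the
expected dimension, exists for every nef class. The class may be irrational and the
manifold may contain no curve and no divisor. On a hyperk\"ahler manifold, every non-zero
isotropic nef class gives in this way a current woven by Lagrangian plaques
(Corollary \ref{cor_hk}).

Another consequence is a positivity criterion (Corollary \ref{cor_disc}). It is well known
that positivity on compact curves does not suffice for a class to be K\"ahler. Positivity
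on discs does.

\begin{theo}
Let $T$ be a positive closed $(1,1)$ current with bounded potentials on a compact K\"ahler
manifold. If $T$ vanishes on no holomorphic disc, then its class is K\"ahler.
\end{theo}

\medskip

The closest earlier results are the following.
\begin{itemize}
\item[-] For potentials of class $C^3$, the kernel of $T$ integrates to a foliation where
$T^p\neq0$ (Bedford--Kalka \cite{bk}). Yang and You \cite{yy} treat $C^2$ potentials in
dimension two.
\item[-] Limits of submanifolds whose genus or curvature is controlled by their volume are
laminar or woven (Bedford--Lyubich--Smillie \cite{bls}, Dujardin \cite{lamin}, Dinh
\cite{dinh}, de Th\'elin \cite{dt1,dt2}). This has mostly been applied to currents of
dynamical origin, see \cite{icm}. If the manifold is projective, $\alpha$ is rational and
$p=n-1$, the adjunction formula shows that these criteria apply to complete intersections
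of divisors in the class $k\alpha+A$, with $A$ a fixed, sufficiently ample class.
\item[-] Eckl \cite{eckl} attached a numerically trivial holomorphic foliation to a
pseudoeffective line bundle. He showed that the codimension of its leaves can exceed the
numerical dimension.
\end{itemize}

Our proof replaces these complete intersections, which do not exist in general, by zero
sets of random holomorphic functions in coordinate balls, in the spirit of Shiffman and
Zelditch \cite{sz}. The zero sets in different balls are unrelated. However, their mean
curvature is governed by Bergman kernels, which can be glued as in Demailly's
regularization theorem \cite{dem}. A global intersection number then bounds the geometry of
the local submanifolds (Theorem \ref{thm_approx}). In codimension at least two, limits of
disjoint plaques may cross, so laminarity needs a separate argument (Section
\ref{sec_laminar}). We do not know whether it holds for potentials which are merely
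bounded. Nor do we address the global geometry of the leaves, for instance the following
question:

{\em If $p=n-1$ and $K_X\cdot\alpha^{n-1}=0$, do the plaques extend to entire curves?}


\section{Nef classes and currents}\label{sec_currents}

\subsection{Woven and laminar currents}\label{subs_def}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and put
$dd^c=\frac{i}{2\pi}\partial\overline\partial$. Let $\alpha$ be a nef class. Its
{\sl numerical dimension} is the largest $p$ such that $\alpha^p\cdot\omega^{n-p}>0$. We
assume that $1\leq p\leq n-1$ and set $q=n-p$. For fixed $A$, as $k\to\infty$,
\begin{equation}\label{eq_growth}
(k\alpha+A\omega)^j\cdot\omega^{n-j}=O\big(k^{\min(j,p)}\big).
\end{equation}
The class of a positive closed current with bounded potentials is nef \cite{dem}. The
powers of such a current are taken in the sense of Bedford and Taylor, and we refer to
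\cite{gz} for the standard facts of pluripotential theory.

Fix finitely many coordinate balls $B_i$ of radius $3$, each relatively compact in a larger
coordinate ball. Let $B_i(r)$ be the concentric ball of radius $r$, and assume that the
$B_i(1)$ cover $X$. We usually drop the index $i$. In $B$ we write $\omega_0=dd^c\abs{x}^2$.
Lebesgue measure is denoted by $\lambda$.

A positive closed current $\Theta$ of bidimension $(q,q)$ is {\sl woven} if in each $B(1)$,
for suitable unitary coordinates $x=(z,w)\in\cc^q\times\cc^p$, it can be written
\begin{equation}\label{eq_woven}
\Theta=\sum_Q\int[\Gamma]\,d\nu_Q(\Gamma).
\end{equation}
Here $Q$ runs through the open dyadic cubes of $\cc^q$, and $\nu_Q$ is a finite measure on a
set of holomorphic graphs over $Q$, called {\sl plaques}. The current is {\sl laminar} if
the representation can be chosen so that any two plaques are {\sl compatible}, that is,
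their intersection is open in both. These are the notions of \cite{bls,dinh,icm}, with the
plaques cut along a grid. A positive closed $(1,1)$ current {\sl vanishes} on a plaque or a
disc if its local potential is pluriharmonic there. It is {\sl singular} on a plaque if its
potential is identically $-\infty$ there.

\subsection{Construction of the plaques}

\begin{thm}\label{thm_woven}
There is a woven positive closed current $\Theta\in\alpha^p$ such that every positive
closed current $S\in\alpha$ vanishes or is singular on almost every plaque. If
$T\in\alpha$ is positive with bounded potentials, one can take $\Theta=T^p$.
\end{thm}

The proof rests on the approximation theorem \ref{thm_approx}. That theorem provides a
positive closed current $\Theta\in\alpha^p$, equal to $T^p$ in the second case. In each
ball $B$, and for infinitely many $k$, it also provides random closed submanifolds
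$Y_k\subset B$ of dimension $q$, with the following properties.
\begin{itemize}
\item[(A)] $k^{-p}\,\EE[Y_k]\to\Theta$ in $B(2)$.
\item[(B)] For every affine subspace $P$ of dimension $p+1$, the set $Y_k\cap P$ is almost
surely a smooth curve. If $\omega_\hyp$ denotes its Poincar\'e area form, then for every
linear subspace $P_0$ of dimension $p+1$,
$$\int_{P\parallel P_0}\EE\Big(\int_{Y_k\cap P\cap B(1)}\omega_\hyp\Big)\,dP\leq Ck^p .$$
Here $dP$ is Lebesgue measure on $P_0^\perp$, and $C$ is independent of $k$ and $P_0$.
\end{itemize}

\medskip
\noindent{\em Proof of the theorem.} Let $m_k$ be the image of
$k^{-p}\,\EE(\vol|_{Y_k\cap\overline{B(3/2)}})$ under $y\mapsto(y,T_yY_k)$. By (A) these
measures have bounded mass, so we may assume that they converge to a measure $m$. By Fubini's
theorem on the unitary group, we can choose the coordinates so that $m$ does not charge the
set of $q$-planes on which $\pi(z,w)=z$ fails to be injective. If $J$ denotes the real
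Jacobian of $\pi|_{Y_k}$, this gives
\begin{equation}\label{eq_vertical}
\lim_{\e\to0}\ \limsup_{k\to\infty}\ m_k\set{J\leq\e}=0 .
\end{equation}

Near a point $y=(z,w)\in Y_k\cap B(1)$ where $J>0$, the manifold $Y_k$ is the graph of a
germ $\varphi_y$. For $r\leq1/4$, say that $y$ has {\sl size} $r$ if $\varphi_y$ extends
holomorphically to the ball $B(z,r)$, with $\abs{\varphi_y-w}\leq1/4$. The extended graph
then lies in $B(3/2)$, hence in $Y_k$ by analytic continuation.

\begin{lem}\label{lem_size}
Let $N_r$ be the set of points of $Y_k\cap B(1)$ where $J>0$ and which do not have size
$r$. Then $\EE\int_{N_r}J\,d\vol\leq Crk^p$.
\end{lem}

\begin{proof}
For a unit vector $v\in\cc^q$, let $P=(z+\cc v)\times\cc^p$. Uniformize the component of
$Y_k\cap P$ through $y$ by a map $\zeta\mapsto(z+h_1(\zeta)v,h_2(\zeta))$ on $\dd$ sending
$0$ to $y$, and set $a(y,v)=\abs{h_1'(0)}$. Up to a constant factor, $\omega_\hyp$ is
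$a^{-2}$ times the pull-back of the area form of the line $z+\cc v$. By (B) and Fubini's
theorem, for each $v$,
$$\EE\int_{Y_k\cap B(1)}a(y,v)^{-2}J\,d\vol\leq Ck^p .$$
Average over $v$ and apply Markov's inequality. Outside a set of points $y$ whose expected
$J\,d\vol$ measure is at most $2Cs^2k^p$, we have $a(y,v)\geq s$ for at least half of the
vectors $v$.

For such $y$ and $v$, since $\abs{h_1}\leq6$, Rouch\'e's theorem gives an inverse branch of
$h_1$ fixing $0$ on the disc of radius $cs^2$. So $t\mapsto\varphi_y(z+tv)-w$ extends to this
disc and is bounded by $6$. If $\varphi_d$ is the homogeneous part of degree $d\geq1$ of
$\varphi_y$ at $z$, it follows that $\abs{\varphi_d}\leq6(cs^2)^{-d}$ on half of the unit sphere.

Now the functions $\frac1d\log\big(\abs{\varphi_d}/\sup_{\abs{v}=1}\abs{\varphi_d}\big)$ are
bounded in $L^1$ of the sphere by a constant depending only on $q$. This is the usual
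compactness of normalized quasi-psh functions on $\mathbb{P}^{q-1}$. Therefore
$\abs{\varphi_d}\leq6(C'/s^{2})^{d}$ on the whole sphere, and $y$ has size $c's^2$. (This
last step is the Sibony--Wong argument \cite{sw}, as used in \cite{dinh}.)
\end{proof}

Consider the dyadic cubes $Q$ of side $2^{-j}$, $j\geq0$. Let $\mathcal G_Q$ be the set of
holomorphic maps $\varphi:2Q\to\cc^p$ whose graph lies in $\overline{B(3/2)}$. It is compact
for the topology of locally uniform convergence. We identify $\varphi$ with its graph
$\Gamma$ over $Q$, and note that $\Gamma\mapsto[\Gamma]$ is continuous.

Say that an element of $\mathcal G_Q$ is {\sl selected} if its graph lies in $Y_k$ and if it
is not the restriction of an element of $\mathcal G_{Q'}$ for a larger cube $Q'$. Let
$\nu_{k,Q}$ be $k^{-p}$ times the expected counting measure of the selected elements. In a
given $Y_k$ the selected graphs are pairwise disjoint. Hence
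$$\Theta_{k,j}:=\sum_{\mathrm{side}(Q)\geq2^{-j}}\int[\Gamma]\,d\nu_{k,Q}
\ \leq\ k^{-p}\,\EE[Y_k].$$
Up to a set of volume zero, every point of size $4\sqrt q\,2^{-j}$ lies on one of these
graphs. By Lemma \ref{lem_size}, for large $j$ the mass in $B(1)$ of the difference of the
two sides is at most $C\big(m_k\set{J\leq\e}+2^{-j}/\e\big)$, for any $\e>0$.

The measures $\nu_{k,Q}$ have bounded mass, because each graph has volume at least
$\lambda(Q)$. Extract a subsequence along which $\nu_{k,Q}\to\nu_Q$ for every $Q$. Let
$k\to\infty$, then $j\to\infty$, then $\e\to0$. By \eqref{eq_vertical} we obtain
\eqref{eq_woven} in $B(1)$. We also obtain that the right hand side of \eqref{eq_woven} is
at most $\Theta$ in $B(2)$.

Finally let $S\in\alpha$ be positive and closed, and let $\e>0$. Since $\alpha+\e\omega$ is
K\"ahler, it contains smooth positive forms $S_l$ whose potentials decrease to those of
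$S+\e\omega$ \cite{dem,bko}. We have
$\int S_l\wedge\Theta\wedge\omega^{q-1}=\e\,\alpha^p\cdot\omega^q$. If $S$ is not singular on
$\Gamma$, then $S_l|_\Gamma\to(S+\e\omega)|_\Gamma$. By Fatou's lemma, the integral of
$\int_\Gamma S\wedge\omega^{q-1}$ over these plaques is at most
$\e\,\alpha^p\cdot\omega^q$. As $\e$ is arbitrary, $S$ vanishes on almost all of
them.\hfill$\square$

\subsection{Two applications}

\begin{cor}\label{cor_disc}
Let $T$ be a positive closed $(1,1)$ current with bounded potentials on a compact K\"ahler
manifold. If its class is not K\"ahler, then $T$ vanishes on some embedded holomorphic disc.
\end{cor}

\begin{proof}
By the theorem of Demailly and P\u aun \cite{dp}, a nef class whose top power has positive
integral on every irreducible subvariety is K\"ahler. So there is an irreducible $Z$ of
positive dimension with $\set{T}^{\dim Z}\cdot Z=0$. Let $T'$ be the pull-back of $T$ to a
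K\"ahler resolution of $Z$. It has bounded potentials, and its class has numerical dimension
$p<\dim Z$. If $p=0$ then $T'=0$ and we are done. Otherwise Theorem \ref{thm_woven} applies
to $(T')^p\neq0$. This current does not charge the exceptional set, so $T'$ vanishes on some
plaque which is not contained in that set. A small disc in this plaque has the required
property.
\end{proof}

\begin{cor}\label{cor_hk}
Let $(X,\sigma)$ be an irreducible holomorphic symplectic manifold of dimension $2m$. Let
$\alpha\neq0$ be a nef class which is isotropic for the Beauville--Bogomolov form. Then
$\alpha^m$ contains a woven positive closed current whose plaques are Lagrangian.
\end{cor}

\begin{proof}
Fujiki's relation \cite{fuj} states that $\int x^{2m}=c\,(x,x)^m$ on $H^2(X,\cc)$, with
$c>0$. We have $(\alpha,\alpha)=(\alpha,\sigma)=(\alpha,\overline\sigma)=0$ and
$(\alpha,\omega)>0$. Polarizing, we find that $\alpha$ has numerical dimension $m$, and that
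$\alpha^m\sigma\overline\sigma\,\omega^{m-2}=0$ if $m\geq2$. On a plaque $\Gamma$, the form
$\sigma\wedge\overline\sigma\wedge\omega^{m-2}$ is a positive multiple of
$\abs{\sigma|_\Gamma}^2d\vol$. So $\sigma$ vanishes on almost every plaque of the current
given by Theorem \ref{thm_woven}. For $m=1$ every curve is Lagrangian.
\end{proof}


\section{The approximation theorem}\label{sec_approx}

\subsection{Local Bergman kernels}\label{subs_bergman}
The following lemma is classical. What matters is that the constant does not depend on the
weight.

\begin{lem}\label{lem_loc}
Let $u$ be a bounded psh function in $B$, let $x\in\overline{B(2)}$ and let
$0<\delta\leq1/2$. There is a constant $C_\delta$, independent of $u$ and $x$, with the
following properties.
\begin{itemize}
\item[(a)] If $f$ is holomorphic in $B(x,\delta)$, there is a holomorphic function $F$ in
$B$ with the same $1$-jet at $x$, such that
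$\int_B\abs{F}^2e^{-u}\leq C_\delta\int_{B(x,\delta)}\abs{f}^2e^{-u}$.
\item[(b)] If $\Pi$ is an affine subspace through $x$, possibly a point, and $f$ is
holomorphic in $\Pi\cap B(x,\delta)$, there is a holomorphic function $F$ in $B$ with
$F(x)=f(x)$, such that
$\int_B\abs{F}^2e^{-u}\leq C_\delta\int_{\Pi\cap B(x,\delta)}\abs{f}^2e^{-u}$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), multiply $f$ by a cut-off function equal to $1$ near $x$. Correct the product by
H\"ormander's theorem with the weight $u+(n+1)\log\abs{\,\cdot-x}^2+\abs{\,\cdot\,}^2$. For
(b), first extend $f$ to $B(x,\delta)$ by the Ohsawa--Takegoshi theorem \cite{ot}, then
apply (a).
\end{proof}

For each $k$, let $T_k$ be a positive closed current with bounded potentials in the class
$k\alpha+c_k\omega$, where $0\leq c_k\leq1$. Let $u_i$ be a bounded potential of $T_k$ in
$B_i$. We omit $k$ from the notation. Constants will never depend on $k$.

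Let $H$ be the space of holomorphic functions in $B$ with
$\norm{f}^2=\int_B\abs{f}^2e^{-u}d\lambda<\infty$. Let $(e_a)$ be an orthonormal basis of
$H$ whose first element is constant. We set
$$K=\sum_a\abs{e_a}^2,\qquad\psi=\log K,\qquad\beta=dd^c\psi,\qquad
D=\frac{\beta^p\wedge\omega_0^q}{\omega_0^n},\qquad\Phi=\log D+(2p+1)\psi .$$
The complex Hessian $L$ of $\psi$ is positive definite, since $H$ contains the affine
functions. Recall that
\begin{equation}\label{eq_extremal}
K(x)=\sup_{\norm{f}\leq1}\abs{f(x)}^2,\qquad
K(x)L_x(\xi)=\sup_{\norm{f}\leq1,\ f(x)=0}\abs{df_x(\xi)}^2 .
\end{equation}
Lagrange's identity gives $K^2L(\xi)=\sum_{a<b}\abs{(e_ade_b-e_bde_a)(\xi)}^2$. Taking
exterior powers, we see that $K^{2p}D$ is a sum of squared moduli of holomorphic functions.
Its logarithm $\Phi-\psi$ is therefore psh, that is,
\begin{equation}\label{eq_phi}
dd^c\Phi\geq\beta>0 .
\end{equation}

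\begin{lem}\label{lem_glue}
There are a constant $A$ and positive closed currents $\Omega$ and $\Omega'$ on $X$, with
continuous potentials, in the classes $\set{T_k}+A\omega$ and $(2p+1)\set{T_k}+A\omega$,
such that in each $B(2)$
$$\beta=\Omega+dd^cg,\qquad dd^c\Phi=\Omega'+dd^cg',\qquad\abs{g},\abs{g'}\leq C.$$
\end{lem}

\begin{proof}
Let $x\in\overline{B_i(2)}\cap\overline{B_j(2)}$. On a ball of fixed size about $x$ we have
$u_i-u_j=2\,\mathrm{Re}\,h$ with $h$ holomorphic. If $f\in H_j$, apply Lemma
\ref{lem_loc}(a) to $e^hf$ in $B_i$, and then exchange $i$ and $j$. By
\eqref{eq_extremal}, $K_ie^{-u_i}$ and $K_je^{-u_j}$ are comparable at $x$, with uniform
constants. The same holds for the forms $\beta_i$ and $\beta_j$, hence for $D_i$ and $D_j$.

Thus the functions $F_i=\psi_i-u_i$ satisfy $\abs{F_i-F_j}\leq C_1$ on
$\overline{B_i(2)}\cap\overline{B_j(2)}$. We glue them as in \cite{dem}. Choose smooth
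functions $-1\leq h_i\leq0$, equal to $0$ on $B_i(1)$ and to $-1$ near $\partial B_i(2)$.
Put
$$F(x)=\max_{i\,:\ x\in B_i(2)}\big(F_i(x)+(C_1+1)h_i(x)\big).$$
Near $\partial B_i(2)$ the index $i$ does not realize the maximum. So
$\Omega=T_k+dd^cF+A\omega$ is positive for a suitable $A$, and has continuous potentials.
Moreover $F-F_i$ is uniformly bounded in $B_i(2)$, which gives the first formula. For the
second, argue in the same way with $F_i=\Phi_i-(2p+1)u_i$.
\end{proof}

The next lemma is where the hypothesis $\alpha^{p+1}\cdot\omega^{q-1}=0$ enters.

\begin{lem}\label{lem_mass}
On each compact subset of $B(2)$, the mass of $(dd^c\Phi)^j$ is
$O\big(k^{\min(j,p)}\big)$. The same holds for $\beta^a\wedge\Omega^{j-a}$, $0\leq a\leq j$.
\end{lem}

\begin{proof}
Let $\chi$ be a test function in $B(2)$, and let
$R=(dd^c\Phi)^{a-1}\wedge(\Omega')^{l}\wedge\omega^{n-a-l}$. Then
$$\int\chi\,dd^c\Phi\wedge R=\int\chi\,\Omega'\wedge R+\int g'\,dd^c\chi\wedge R .$$
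By induction on $a$, the local mass of $(dd^c\Phi)^a\wedge(\Omega')^l$ is at most
$C\max_{j\leq a+l}\int_X(\Omega')^j\wedge\omega^{n-j}$. We conclude by
\eqref{eq_growth}. The proof for $\beta$ and $\Omega$ is identical.
\end{proof}

\subsection{Approximation}
Let $\xi_{l,a}$ be independent standard complex Gaussian variables. The series
$f_l=\sum_a\xi_{l,a}e_a$ almost surely converge locally uniformly in $B$. We define
$$Y_k=\set{f_1=\dots=f_p=0}.$$
Since $e_1$ is constant, Sard's theorem shows that $0$ is almost surely a regular value of
$f=(f_1,\dots,f_p)$. The same is true of the restriction of $f$ to any given affine
subspace $P$. We have $\EE\log\abs{f_l}^2=\psi+\mathrm{const}$. By the Poincar\'e--Lelong
formula and independence (see \cite{sz}),
\begin{equation}\label{eq_mean}
\EE[Y_k]=\beta^p,\qquad\EE[Y_k\cap P]=\beta^p|_P .
\end{equation}

\begin{thm}\label{thm_approx}
The submanifolds $Y_k$ satisfy {\rm(B)}. Along a subsequence, they satisfy {\rm(A)} in
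every ball, for one and the same positive closed current $\Theta\in\alpha^p$. If $T_k=kT$,
where $T\in\alpha$ has bounded potentials, then $\Theta=T^p$.
\end{thm}

For Theorem \ref{thm_woven} we take $T_k=kT$ if $T$ is given. Otherwise we take for $T_k$
any K\"ahler form in $k\alpha+\omega$. The proof has four steps.\\

{\em The limit current.} Along a subsequence, $k^{-p}\Omega^p$ converges to a positive
closed current $\Theta$, whose class is $\alpha^p$. In $B(2)$,
$$\beta^p-\Omega^p=dd^c\Big(g\sum_{a=0}^{p-1}\beta^a\wedge\Omega^{p-1-a}\Big).$$
By Lemma \ref{lem_mass}, the current in parentheses has local mass $O(k^{p-1})$. Together
with \eqref{eq_mean}, this proves (A).

Assume now that $T_k=kT$, and write $T=dd^cu$ in $B$, so that the weight is $ku$. Lemma
\ref{lem_loc}(b), applied to a point, and the submean inequality give
$$u(x)-\frac Ck\leq\frac{\psi(x)}k\leq\sup_{B(x,r)}u+\frac{C(r)}k,\qquad x\in B(2).$$
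The suprema are bounded psh functions which decrease to $u$ as $r\to0$. So $\psi/k$ is
uniformly bounded and converges to $u$ in capacity. Hence $k^{-p}\beta^p\to T^p$.\\

{\em The Poincar\'e metric of a slice.} Fix $P$ of dimension $p+1$, and let
$\mathcal C=Y_k\cap P$. Let $\partial f$ be the $p\times(p+1)$ Jacobian matrix of $f|_P$ in
unitary coordinates, and set
$$G=\det(\partial f\,\partial f^*),\qquad Z=\frac{G}{K^pD}.$$
Normalize the Poincar\'e form of $\dd$ as $-dd^c\log(1-\abs{\zeta}^2)$, and write
$\omega_\hyp=e^{\rho}\,\omega_0$ on $\mathcal C$. Since $\mathcal C$ lies in a ball of
radius $3$, Cauchy's inequality gives $\rho\geq-\log9$. Hence
$\abs{\rho}\leq3+2e^{\rho/2}$.

The velocity of a local parametrization of $\mathcal C$ is a non-vanishing holomorphic
multiple of the vector of signed maximal minors of $\partial f$. The squared norm of this
vector is $G$. The curvature equation for $\omega_\hyp$ thus reads
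$2\omega_\hyp=dd^c(\rho+\log G)$ on $\mathcal C$. Since $\log G=\log Z+\Phi-(p+1)\psi$, we get
$$2\omega_\hyp\leq dd^c(\rho+\log Z)+dd^c\Phi\quad\text{on }\mathcal C.$$

Let $0\leq\eta\leq1$ be a test function equal to $1$ on $B(1)$, with support
$E\subset B(2)$. Put $\chi=\eta^4$, so that $\pm dd^c\chi\leq C\eta^2\omega_0$. Multiply the
last inequality by $\chi$ and integrate by parts. We have
$C\eta^2\abs{\rho}\leq\chi e^\rho+C'\,\mathbf 1_E$, so the term containing $\rho$ can be
absorbed. This leaves
\begin{equation}\label{eq_hyp}
\int_{\mathcal C}\chi\,\omega_\hyp\leq
C\int_{\mathcal C\cap E}\big(1+\abs{\log Z}\big)\,\omega_0
+\int_{\mathcal C}\chi\,dd^c\Phi .
\end{equation}

{\em Taking expectations.} The density of $f(x)$ at $0$ is $(\pi K(x))^{-p}$. The Kac--Rice
formula \cite[Chap.~6]{aw} therefore gives
$$\EE\int_{\mathcal C\cap E}\big(1+\abs{\log Z}\big)\,\omega_0
=c\int_{P\cap E}D(x)\ \EE\Big(Z\big(1+\abs{\log Z}\big)\ \Big|\ f(x)=0\Big)\,d\lambda(x).$$
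Conditionally on $f(x)=0$, the rows of $\partial f(x)$ are independent centered Gaussian
vectors with covariance $K(x)L_x|_P$. Let $\lambda_0,\dots,\lambda_p$ be the eigenvalues of
$L_x|_P$. By the Cauchy--Binet formula, $G/K^p$ has the law of
$$\sum_{\abs{I}=p}\Big(\prod_{i\in I}\lambda_i\Big)\abs{\det M_I}^2,$$
where the $\det M_I$ are the maximal minors of a standard Gaussian $p\times(p+1)$ matrix.
Each product $\prod_{i\in I}\lambda_i$ is at most the $p$-th elementary symmetric function
of the eigenvalues of $L_x$, which is a constant multiple of $D(x)$. So the conditional
second moment of $Z$ is bounded by a constant depending only on $n$. As
$Z(1+\abs{\log Z})\leq2(1+Z^2)$, the first term on the right of \eqref{eq_hyp} has
expectation at most $C\int_{P\cap E}D\,d\lambda$.

By \eqref{eq_mean} and \eqref{eq_phi}, the expectation of the second term is
$\int_P\chi\,dd^c\Phi\wedge\beta^p\leq\int_P\chi\,(dd^c\Phi)^{p+1}$.\\

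{\em Conclusion.} Integrating over the subspaces $P$ parallel to $P_0$, we get
$$\int_{P\parallel P_0}\EE\Big(\int_{\mathcal C}\chi\,\omega_\hyp\Big)dP\leq
C\int_E\beta^p\wedge\omega_0^q+C\int_E(dd^c\Phi)^{p+1}\wedge\omega_0^{q-1}.$$
Both terms are $O(k^p)$ by Lemma \ref{lem_mass}. This is (B).\hfill$\square$


\section{Laminarity}\label{sec_laminar}

\begin{thm}\label{thm_laminar}
If $T\in\alpha$ is a positive closed current with H\"older continuous potentials, then
$T^p$ is laminar.
\end{thm}

We work in a ball $B$, with the coordinates $(z,w)$ and the measures $\nu_Q$ constructed in
Section \ref{sec_currents}. Write $T=dd^cu$, where $u$ is H\"older of exponent
$\gamma\leq1$. We use the notation of \S\ref{subs_bergman} for the weight $ku$, now with the
index $k$ displayed.

The idea is the following. An extremal function for $K_k$ stays large along a plaque, and
also along the plaques that cross it. Each of these plaques uses up a definite part of its
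norm, so there can be only finitely many of them.

\subsection{Transverse localization}
For $y=(z,w)\in\overline{B(3/2)}$ and $\delta\leq1/4$, let $V(y,\delta)$ be the vertical
ball $\set{z}\times B(w,\delta)$. Define
$$K_k^\delta(y)=\sup\Big\{\abs{f(y)}^2\ :\ f\text{ holomorphic in }V(y,\delta),\
\int_{V(y,\delta)}\abs{f}^2e^{-ku}d\lambda\leq1\Big\}.$$
Lemma \ref{lem_loc} gives $K_k^\delta\leq C_\delta K_k$. At typical points the dependence on
$\delta$ disappears as $k\to\infty$.

\begin{lem}\label{lem_peak}
There is a constant $C_0$ such that, for every $z$ and for $(dd^cu(z,\cdot))^p$-almost every
$w$ with $y=(z,w)\in\overline{B(3/2)}$, the following holds:
\begin{equation}\label{eq_peak}
\text{for every }\delta\in(0,1/4],\quad K_k^\delta(y)\leq C_0K_k(y)\ \text{ for all large }k.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem_loc}(b), it suffices to prove this with $K_k^{1/4}$ in place of $K_k$. So
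we fix $z$, work in the slice $V$ of $B(2)$, and write $u$ for $u(z,\cdot)$. Let
$\mu=(dd^cu)^p$.\\

{\em A barrier.} For $t>0$, let $u_t$ be the largest psh function in $V$ below
$u-t\abs{w}^2$. Its Monge--Amp\`ere measure is carried by the closed set
$E_t=\set{u_t=u-t\abs{w}^2}$. Since $u_t+t\abs{w}^2\leq u$, with equality on $E_t$, the
maximum principle for Monge--Amp\`ere measures gives $(dd^cu_t)^p\leq\mathbf 1_{E_t}\mu$. As
$t\to0$, $u_t\to u$ uniformly, so the left hand side converges to $\mu$. It follows that
$\mu$-almost every point belongs to some $E_t$.

Take such a point as origin. After adding an affine function to $u_t$, we obtain a psh
function $v_0\leq u-t\abs{w}^2$ with $v_0(0)=u(0)$. For $\tau_0$ small and $C_1$ large, set
$$v(w)=\sup_{\abs{\tau}\leq\tau_0}\big(v_0(w+\tau)-C_1\abs{\tau}^\gamma\big)-u(w).$$
Then $u+v$ is psh near $0$. The H\"older continuity of $u$ gives, near $0$,
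\begin{equation}\label{eq_barrier}
-C_2\abs{w}^\gamma\leq v(w)\leq-\tfrac t2\abs{w}^2 .
\end{equation}
For the lower bound take $\tau=-w$. For the upper bound use
$\abs{w+\tau}^2\geq\frac12\abs{w}^2-\abs{\tau}^2$.\\

{\em A pole.} Fix $\delta$. We construct a constant $M$ and a function $G\leq1$ on
$B(0,1/4)$, with compact support in $B(0,\delta)$ and locally bounded off $0$, such that
\begin{equation}\label{eq_pole}
Mu+G\text{ is psh},\qquad G\leq p\log\abs{w}^2+O(1)\ \text{ near }0 .
\end{equation}

Put $\ell=\log\abs{w}^2$ and $b=1+2/\gamma$. For large $s$, consider $F_s=\ell+e^sv+bs$. By
\eqref{eq_barrier}, $F_s>0$ near the sphere $\set{\ell=-2s/\gamma}$, and $F_s<0$ near the
sphere $\set{\ell=-s/2}$. Define $A_s$ to be $F_s$ inside the first sphere, $\max(F_s,0)$
between the two spheres, and $0$ outside the second. Then $e^su+A_s$ is psh, and
$$A_s\leq bs\ \text{ everywhere},\qquad A_s\leq\ell+bs\leq\ell/2\ \text{ on }
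\set{\ell\leq-2bs}.$$
Choose $s_0$ large, with $e^{-s_0/2}<\delta^2$, and put
$$s_j=(4b)^js_0,\qquad a_0=\frac1{bs_0},\qquad a_j=\frac{a_0+\dots+a_{j-1}}{4b}\quad(j\geq1).$$
The partial sums of the $a_j$ grow geometrically, so $a_0+\dots+a_N\geq p$ for some $N$. Let
$G=\sum_{j\leq N}a_jA_{s_j}$. Then \eqref{eq_pole} holds with $M=\sum_{j\leq N} a_je^{s_j}$.

It remains to check that $G\leq1$. At a given point with $\ell<-s_0/2$, let $j\leq N$ be the
largest index with $\ell<-s_j/2$. If $j=0$ then $G\leq a_0bs_0=1$. If $j\geq1$, then
$\ell<-2bs_i$ for all $i<j$, so $A_{s_i}\leq-s_j/4$. Hence
$G\leq a_jbs_j-(a_0+\dots+a_{j-1})s_j/4=0$.\\

{\em Extension.} Let $k\geq4M$. The function $\phi=ku+G+e^G$ is psh, because $t\mapsto t+e^t$
is convex with derivative between $1$ and $4$ for $t\leq1$. Off the origin,
$i\partial\overline\partial\phi\geq e^G\,i\partial G\wedge\overline\partial G$. Let $\theta$
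be a fixed smooth function, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$.
Given $f$ holomorphic in $B(0,\delta)$, the form $\vartheta=\overline\partial(\theta(G)f)$
satisfies
$$i\,\overline\vartheta\wedge\vartheta\leq
C\abs{f}^2\,\mathbf 1_{\set{-2\leq G\leq-1}}\ i\partial\overline\partial\phi .$$
H\"ormander's estimate for non-smooth weights \cite{bl} states that if
$i\,\overline\vartheta\wedge\vartheta\leq h\,i\partial\overline\partial\phi$, with $h$ locally
bounded, on a pseudoconvex domain, then $\overline\partial g=\vartheta$ has a solution with
$\int\abs{g}^2e^{-\phi}\leq\int he^{-\phi}$. We apply it in $B(0,1/4)$ and get
$$\int\abs{g}^2e^{-ku-G}\leq C\int_{B(0,\delta)}\abs{f}^2e^{-ku},$$
with an absolute constant $C$. Near $0$, $g$ is holomorphic and $e^{-G}$ is not integrable,
so $g(0)=0$. Since $G\leq1$, the holomorphic function $\theta(G)f-g$ shows that
$K_k^\delta(y)\leq CK_k^{1/4}(y)$.
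\end{proof}

Up to a constant, $T^p\wedge(dd^c\abs{z}^2)^q=\int(dd^cu(z,\cdot))^p\,d\lambda(z)$. Since
$\int[\Gamma]d\nu_Q\leq T^p$, we deduce that for $\nu_Q$-almost every graph
$\Gamma=\set{w=\varphi(z)}$, property \eqref{eq_peak} holds at $(z,\varphi(z))$ for almost
every $z\in Q$.

\subsection{Crossings}
Let $\mathbf e_k(x)=(e_a(x))_a\in\ell^2$. Let $d_k(x,y)\in[0,\pi/2]$ be the angle between the
complex lines spanned by $\mathbf e_k(x)$ and $\mathbf e_k(y)$. It satisfies the triangle
inequality. For each $x$, the function
$f_x=\langle\mathbf e_k(\cdot),\mathbf e_k(x)\rangle/\norm{\mathbf e_k(x)}$ has norm $1$ in
$H$, and
\begin{equation}\label{eq_angle}
\abs{f_x(y)}^2=K_k(y)\cos^2d_k(x,y).
\end{equation}
Let $\Gamma$ be the graph of $\varphi$ over $Q$, and let $R$ be a dyadic cube of side $r$
with $4R\subset Q$. We set
$$a_k(\Gamma,R)=r^{2-2q}\int_{4R}dd^c\big(\psi_k(z,\varphi(z))\big)\wedge
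(dd^c\abs{z}^2)^{q-1}.$$

\begin{lem}\label{lem_diam}
There is $\e_0>0$, depending only on $q$, such that if $a_k(\Gamma,R)<\e_0$, then the part of
$\Gamma$ over $R$ has diameter less than $\pi/8$ for $d_k$.
\end{lem}

\begin{proof}
By scaling we may assume $r=1$. Write $\e=a_k(\Gamma,R)$. Solving the $dd^c$ equation with
$L^1$ bounds, we can write $\psi_k(z,\varphi(z))=2\,\mathrm{Re}\,h+g$ on $3R$. Here $h$ is
holomorphic, $g\leq0$ is psh, and $\norm{g}_{L^1}\leq C\e$. The holomorphic map
$\mathbf f=e^{-h}\,\mathbf e_k(z,\varphi(z))$ satisfies $\norm{\mathbf f}^2=e^g\leq1$. For a
cut-off function $\chi$ in $3R$, equal to $1$ on $2R$,
$$\int_{2R}\norm{\partial\mathbf f}^2\leq C\int(e^g-1)\Delta\chi\leq C\e .$$
By the submean inequality, $\norm{\partial\mathbf f}\leq C\sqrt\e$ on $R$. If $\e$ is small,
then $\norm{\mathbf f}\geq1/2$ at some point of $R$, and the result follows.
\end{proof}

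\noindent{\em Proof of Theorem \ref{thm_laminar}.} We first cut the plaques into pieces to
which Lemma \ref{lem_diam} applies.\\

{\em Tame plaques.} By \eqref{eq_growth}, $\int_X\Omega\wedge T^p\wedge\omega^{q-1}=O(1)$.
Lemma \ref{lem_glue} and an integration by parts then show that $\beta_k\wedge T^p$ has
bounded mass on $\overline{B(3/2)}$. Hence, for each $Q$ and each $r$,
\begin{equation}\label{eq_area}
\sum_{\mathrm{side}(R)=r}\int a_k(\Gamma,R)\,d\nu_Q(\Gamma)\leq Cr^{2-2q}.
\end{equation}
By the theorem of Koml\'os \cite{ko}, a bounded sequence in $L^1$ has a subsequence whose
Ces\`aro means, and those of any further subsequence, converge almost everywhere. By a
diagonal extraction we may assume that for all $Q$ and $R$, the Ces\`aro means of
$a_k(\Gamma,R)$ converge to a limit $a(\Gamma,R)$ for $\nu_Q$-almost every $\Gamma$. By
Fatou's lemma, $a$ also satisfies \eqref{eq_area}.

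Say that $\Gamma$ is {\sl tame} over $R$ if $a(\Gamma,R)$ exists and is less than $\e_0/4$,
and if \eqref{eq_peak} holds at almost every point of $\Gamma$ over $R$. Consider the pairs
$(\Gamma,z)$ such that $z$ lies in a cube $R$ of side $r$, with $4R\subset Q$, over which
$\Gamma$ is not tame. By \eqref{eq_area} their $\nu_Q\otimes\lambda$ measure is $O(r^2)$. So
almost every plaque is covered, up to a set of volume zero, by its restrictions to the
maximal cubes over which it is tame. By inner regularity, we can rewrite \eqref{eq_woven} as
$$T^p=\sum_{i\geq1}\int_{\mathcal A_i}[\Gamma]\,d\nu_i(\Gamma),$$
where each $\mathcal A_i$ is a compact family of tame graphs over a cube $R_i$.\\

{\em Each plaque meets finitely many plaques of each family.} Suppose that
$\Gamma\in\mathcal A_i$ meets distinct graphs $\Gamma_1,\dots,\Gamma_m\in\mathcal A_{i'}$,
defined by $\varphi_1,\dots,\varphi_m$. For almost every $z\in R_{i'}$, the points
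$y_j(z)=(z,\varphi_j(z))$ are distinct and satisfy \eqref{eq_peak}. So there are $\delta>0$,
an integer $k_0$, and a set $E\subset R_{i'}$ with $\lambda(E)\geq\lambda(R_{i'})/2$, with the
following property. For $z\in E$ the balls $V(y_j(z),\delta)$ are disjoint, and
$K_k^\delta(y_j(z))\leq C_0K_k(y_j(z))$ for all $j$ and all $k\geq k_0$.

By tameness, there is $k\geq k_0$ with
$$a_k(\Gamma,R_i)+\frac1m\sum_{j=1}^ma_k(\Gamma_j,R_{i'})<\frac{\e_0}2 .$$
For this $k$, Lemma \ref{lem_diam} applies to $\Gamma$ and to at least $m/2$ of the
$\Gamma_j$. Fix $x\in\Gamma$. Each of these $\Gamma_j$ meets $\Gamma$, so all its points are
at distance less than $\pi/4$ from $x$. By \eqref{eq_angle}, $\abs{f_x}^2\geq K_k/2$ on them.
Therefore
$$1=\norm{f_x}^2\geq\int_E\sum_{j=1}^m\frac{\abs{f_x(y_j(z))}^2}{K_k^\delta(y_j(z))}\,
d\lambda(z)\geq\frac{m\,\lambda(R_{i'})}{8C_0},$$
which bounds $m$.\\

{\em Cutting out the crossings.} For $\Gamma\in\mathcal A_i$, let $I(\Gamma)\subset R_i$ be
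the set of points over which $\Gamma$ meets a graph of
$\mathcal A_1\cup\dots\cup\mathcal A_i$ not compatible with it. By the previous step,
$I(\Gamma)$ is a finite union of proper analytic subsets of dyadic cubes. Its closure thus
has measure zero. Replace $\Gamma$ by its restrictions to the maximal dyadic cubes of $R_i$
which avoid $I(\Gamma)$. This does not change $[\Gamma]$. The operation is measurable,
because for each cube $R$ the set of $\Gamma\in\mathcal A_i$ with
$I(\Gamma)\cap R\neq\emptyset$ is $\sigma$-compact.

By construction, a plaque cut from $\mathcal A_i$ is compatible with every plaque cut from
$\mathcal A_{i'}$ for $i'\leq i$. So all the new plaques are compatible, and $T^p$ is
laminar.\hfill$\square$


\end{document}
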